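# Convex integration for stationary points of polyconvex integrals

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We consider variational integrals $I(u)=\int_\Omega F(\nabla u)$, where $\Omega\subset\mathbf R^n$ is bounded and open, $u\colon\Omega\to\mathbf R^m$ is Lipschitz, and $F$ is a smooth function on the space $M^{m\times n}$ of real $m\times n$ matrices. The map $u$ is *stationary* if it is critical for variations of both the dependent and the independent variables, that is, if it is a weak solution of
$$\operatorname{div}DF(\nabla u)=0,\tag{1}$$
$$\operatorname{div}\big(\nabla u^t\,DF(\nabla u)-F(\nabla u)\,\mathrm{Id}\big)=0.\tag{2}$$
Lipschitz minimizers satisfy both equations. For smooth maps (2) follows from (1), but for Lipschitz maps it is an additional restriction.

Evans [Ev 86] proved that minimizers are smooth off a closed null set when $F$ is strongly quasiconvex with bounded second derivatives. Equation (1) alone gives no such result. After partial results of Scheffer [Sch 74], Müller and Šverák [MŠ 03, Theorem 4.1] constructed a smooth strongly quasiconvex $F$ on $M^{2\times2}$ for which (1) has Lipschitz solutions that are nowhere $C^1$. Kristensen and Taheri [KT 03] showed that such solutions can be weak local minimizers, and Székelyhidi [Sz 04] that $F$ can be strongly polyconvex. Mazowiecka and Schikorra [MSc 24] treated all dimensions.

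Whether (2) restores partial regularity has remained open; see [DDKT 21] and the recent account in [GT 26a]. De Lellis, De Philippis, Kirchheim and Tione [DDKT 21] proved that for strictly polyconvex $F$ the system (1)–(2) admits none of the $T_N$-configurations on which the above examples rest. They regarded this as evidence for a regularity theorem of Allard type. Hirsch and Tione [HT 21] extended the obstruction to graphs with multiplicity, and obtained a degenerate example with multiplicity by allowing the integrand to change sign. Partial regularity is known near the area integrand [Ti 21], under stronger ellipticity conditions [DT 22], [DFT 26], and for conformally invariant, frame indifferent integrands in the plane [GT 26a]. In the other direction, stationary points need not form a compact class for large $m$ (see the discussion in [GT 26a]), and a minimizer can have a point singularity when $n=2$ [GT 26b].

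We show that partial regularity fails for stationary points. *For all $m,n\ge2$ with $(m,n)\ne(2,2)$ there is a smooth strongly polyconvex $F$ with bounded second derivatives for which (1) and (2) have a common Lipschitz solution that is not $C^1$ on any open set.* The solution is also a weak local minimizer. The main result is Theorem 4.1, which treats $(m,n)=(3,2)$ and $(2,3)$. There the solutions are $C^0$-dense among maps with small gradient, and they persist under $C^2$-small changes of $F$. The other dimensions follow in Corollary 4.1.

As an application, Corollary 4.2 gives a smooth uniformly convex norm on $n$-vectors with a stationary Lipschitz graph of multiplicity one that has no regular point. Thus Allard's regularity theorem [Al 72] does not extend to general elliptic integrands in these dimensions.

We do not settle the case $m=n=2$. The remark at the end of the paper explains why the construction cannot reach it.

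The obstruction of [DDKT 21] is avoided by inserting small oscillations before each arm of a $T_N$-configuration. Their quadratic effect corrects the error in (2), much as the oscillations of Nash [Na 54] correct a metric. We choose $F$ so anisotropic that a negligible amplitude suffices. The deviations that these oscillations cause are removed by varying the lengths of the arms. We also use the lamination lemma of [MŠ 03], the first-order formulation of [DDKT 21], the interpolation of polyconvex functions through finitely many inequalities from [Sz 04], and the Baire category method in the form given in [Ki 03].

## 2. Preliminaries

We write $X\cdot Y=\operatorname{tr}X^tY$ and $a\otimes\xi=a\xi^t$, and we take divergences row by row. A function $F$ is *polyconvex* if it is a convex function of the minors of $X$. It is *strongly polyconvex* if $F-\delta|X|^2$ is polyconvex for some $\delta>0$; this implies strong quasiconvexity. A *null form* is a linear combination of $2\times2$ minors.

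"Piecewise" refers to a countable family of disjoint open sets which covers the domain up to a null set. A map $v$ admits a *fine $C^0$-approximation* by a class of maps if, for every continuous positive function $\epsilon(x)$, the class contains some $u$ with $|u-v|<\epsilon$ pointwise.

A *state* is an element $A=(X,Y,Z)$ of $\mathbf E=M^{m\times n}\times M^{m\times n}\times M^{n\times n}$. Put
$$K_F=\{(X,\ DF(X),\ X^tDF(X)-F(X)\,\mathrm{Id})\}.$$
Then $u$ is stationary exactly when $(\nabla u,Y,Z)\in K_F$ a.e. for some divergence-free $Y$ and $Z$. Plane waves with normal $\xi\neq0$ have their amplitudes in
$$\Lambda_\xi=\{(a\otimes\xi,Y,Z):\ a\in\mathbf R^m,\ Y\xi=0,\ Z\xi=0\}.$$
We set $\Lambda=\bigcup_\xi\Lambda_\xi$.

A *perturbation* in a bounded open set $\omega$ is a bounded field $(\nabla\varphi,Y,Z)$ on $\mathbf R^n$ such that $\varphi,Y,Z$ vanish outside $\omega$ and $\operatorname{div}Y=\operatorname{div}Z=0$ in $\mathbf R^n$. Bounded weak$^*$ limits of perturbations in $\omega$ are perturbations in $\omega$.

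A *laminate* is a probability measure on $\mathbf E$ obtained from a Dirac mass by finitely many splittings. A splitting replaces a portion of an atom by two atoms with the same total mass and center of mass, whose difference lies in $\Lambda$. For $V\subset\mathbf E$, let $V^{\rm lc}$ be the set of centers of mass of laminates supported in $V$. Then $V\subset V^{\rm lc}=(V^{\rm lc})^{\rm lc}$. Translating laminates shows that $V^{\rm lc}$ is open if $V$ is open.

We denote by $\mathfrak m(t_1,\dots,t_N)$ the convolution of $\max_it_i$ with a product of copies of an even mollifier supported in $[-w,w]$. This function is smooth, symmetric, convex and nondecreasing in each variable. It commutes with adding a common constant to the variables, and it equals $t_i$ when $t_i$ exceeds all the other variables by more than $2w$.

## 3. Constructions

### 3.1. The basic construction

**Lemma 3.1.** *Let $\nu=\sum\lambda_j\delta_{A_j}$ be a laminate with center of mass $A$, let $\omega$ be bounded and open, and let $\delta>0$. There are piecewise constant perturbations $\mathbf b_k$ in $\omega$, converging weakly$^*$ to zero, with the following properties. The field $A+\mathbf b_k$ is within $\delta$ of $\operatorname{supp}\nu$ a.e. in $\omega$, and it is within $\delta$ of $A_j$ on a subset of measure at least $\lambda_j|\omega|$.*

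*Proof.* We use [MŠ 03, Lemma 3.2], which states the following. Let $\sum\mu_j\delta_{C_j}$ be obtained from $\delta_0$ by finitely many rank-one splittings in $M^{N\times n}$, and let $\delta'$ be small. Then the zero map on $\omega$ admits a fine $C^0$-approximation by piecewise affine Lipschitz maps $w$ whose gradient is within $\delta'$ of $\{C_j\}$ a.e., and within $\delta'$ of $C_j$ on a set of measure $\mu_j|\omega|$.

Take $w=(\varphi,V^1,\dots,V^{m+n})$ with $V^i$ skew-symmetric $n\times n$ matrices. Let $\Pi\nabla w$ be the state whose first component is $\nabla\varphi$ and whose remaining rows are the divergence-free fields $\operatorname{div}V^i$. The map $\Pi$ is linear. If $|\xi|=1$ and $y\perp\xi$, then $(y\otimes\xi-\xi\otimes y)\xi=y$. Hence every element of $\Lambda_\xi$ is the image under $\Pi$ of a matrix $b\otimes\xi$. We can therefore lift the translate of $\nu$ by $-A$, one splitting at a time, and apply the quoted result with $|w(x)|\le\operatorname{dist}(x,\partial\omega)/k$. Extend $w$ by zero and put $\mathbf b_k=\Pi\nabla w$. ∎

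### 3.2. Closed relations

We write $X_A$ for the first component of a state $A$.

**Theorem 3.1.** *Let $K\subset\mathbf E$ be compact, let $U\subset\mathbf E$ be bounded and open, and let $0<\lambda_0<1$. Assume that every point of $U$ is the center of mass of a laminate whose atoms have the form $(1-\lambda)A^*+\lambda B$, where $0<\lambda<\lambda_0$,*
$$A^*\in K,\qquad B\in U,\qquad B-A^*\in\Lambda,\qquad |X_B-X_{A^*}|>1,$$
*and $(1-\lambda')A^*+\lambda'B\in U$ for all $\lambda'\in(0,\lambda_0)$.*

*Then for each $A_0\in U$ and each bounded open $\omega$ there is a perturbation $\mathbf b$ in $\omega$ such that $A_0+\mathbf b\in K$ a.e. in $\omega$, and the first component of $\mathbf b$ has essential oscillation greater than $1$ on every nonempty open subset of $\omega$.*

*Proof.* Let $A\in U$ and $\delta>0$. Split each atom $(1-\lambda)A^*+\lambda B$ into $B$ and $(1-\lambda')A^*+\lambda'B$, with $\lambda'$ very small. This gives a laminate supported in $U$, with center of mass $A$, such that

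- (a) it has two atoms whose first components differ by more than $1$;
- (b) all its mass, except the mass at most $\lambda_0$ on the points $B$, lies within $\delta$ of $K$.

Repeating the procedure on the points $B$, we obtain laminates supported in $U$, with center of mass $A$, for which the mean distance to $K$ is arbitrarily small.

Let $\mathcal X_0$ be the set of piecewise constant perturbations in $\omega$ with $A_0+\mathbf b\in U$ a.e. Its weak$^*$ closure $\mathcal X$ is a nonempty compact metrizable space. Apply Lemma 3.1 on finitely many pieces which fill most of $\omega$. It shows that every element of $\mathcal X_0$, and hence of $\mathcal X$, is a weak$^*$ limit of elements $\mathbf b_k\in\mathcal X_0$ with $\int_\omega\operatorname{dist}(A_0+\mathbf b_k,K)\to0$.

The inclusion $\mathcal X\to L^2$ is a pointwise limit of continuous maps, namely mollifications. Its points of continuity therefore form a residual set. At each of them $A_0+\mathbf b\in K$ a.e.

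For a ball $\omega'\subset\omega$, consider the elements of $\mathcal X$ whose first component has essential oscillation at most $1$ on $\omega'$. They form a weakly$^*$ closed set. By (a) and Lemma 3.1, every element of $\mathcal X_0$ is a limit of elements outside this set, so the set is nowhere dense. Apply Baire's theorem, using a countable base of balls. ∎

## 4. Applications to stationary points

**Theorem 4.1.** *Let $(m,n)$ be $(3,2)$ or $(2,3)$. There are a smooth strongly polyconvex function $F_0$ on $M^{m\times n}$ with bounded second derivatives, and numbers $R,\delta>0$, with the following property. Let $F$ be a $C^2$-function with $\|F-F_0\|_{C^2(\{|X|\le R\})}\le\delta$. Then every piecewise affine Lipschitz map $v\colon\Omega\to\mathbf R^m$ with $|\nabla v|<\delta$ admits a fine $C^0$-approximation by Lipschitz maps $u$ such that*

1. *$u$ satisfies both (1) and (2), and $u=v$ on $\partial\Omega$;*
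2. *the essential oscillation of $\nabla u$ exceeds $1$ on every nonempty open subset of $\Omega$;*
3. *for some $c>0$ we have $I(u+\varphi)\ge I(u)+c\int|\nabla\varphi|^2$ whenever $\varphi$ is compactly supported and has sufficiently small Lipschitz constant.*

The proof is completed in Section 4.5. Its plan is as follows. The set $K_F$ will lie in a layer of thickness $\varepsilon$, and we work in coordinates which magnify the layer. In the limit $\varepsilon=0$ we construct a closed polygon whose sides, when prolonged, meet $K_F$. We also arrange that any small deviation from the polygon can be removed by changing the lengths of the sides. For $\varepsilon>0$ the sides fail to have directions in $\Lambda$, but only by $O(\varepsilon)$. Oscillations of size $O(\sqrt\varepsilon)$ remove this error exactly.

### 4.1. Rescaled coordinates

Until Section 4.6, $(m,n)$ is $(3,2)$ or $(2,3)$, and the index $l$ runs through $0,\dots,n$. We choose unit vectors $a_l\in\mathbf R^m$ and vectors $\xi_l\in\mathbf R^n$ as follows.

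- If $n=2$, then $a_0,a_1,a_2$ is the standard basis of $\mathbf R^3$, and $(\xi_0,\xi_1,\xi_2)=(e_1,e_2,e_1+e_2)$.
- If $n=3$, then $a_l=(\cos\frac{l\pi}4,\sin\frac{l\pi}4)$, and $(\xi_0,\dots,\xi_3)=(e_1,e_2,e_3,e_1-e_2+e_3)$.

Any $n$ of the $\xi_l$ form a basis. Put $v_l=a_l\otimes\xi_l$ and let $L$ be the span of the $v_l$.

**Lemma 4.1.** *The $v_l$ form a basis of $L$, and $\dim L^\perp=m$. For each $l$ the space $\{\sigma\in L^\perp:\sigma\xi_l=0\}$ is spanned by a single unit matrix $\sigma_l$. The $\sigma_l$ span $L^\perp$. The vector $\eta_l=\sigma_l^ta_l$ satisfies $\eta_l\cdot\xi_l=0$ and $\eta_l\cdot\xi_j\ne0$ for $j\ne l$.*

*Proof.* For $n=2$, the space $L^\perp$ is spanned by the matrices $a_l\otimes\xi_l^\perp$, and $\sigma_l$ is a multiple of $a_l\otimes\xi_l^\perp$.

For $n=3$, a matrix $\sigma$ lies in $L^\perp$ exactly when $\sigma\xi_j=t_ja_j^\perp$ for some numbers $t_j$. This identifies $L^\perp$ with the plane $\{t\in\mathbf R^4:\sum(-1)^jt_ja_j=0\}$. Any two of the $a_j$ are independent. Hence $t_l=0$ defines a line in this plane, and at its nonzero points the other three $t_j$ do not vanish. These lines are distinct, and $\eta_l\cdot\xi_j=t_j\,a_l\cdot a_j^\perp\neq0$ for $j\neq l$.

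In both cases $\dim L=6-m=n+1$. ∎

Put $R_l=v_l^t\sigma_l=\xi_l\otimes\eta_l$. By the lemma,
$$R_l\xi_l=0,\qquad\text{and the vectors }R_j\xi_l,\ j\ne l,\text{ form a basis of }\mathbf R^n.\tag{3}$$
In particular the $R_l$ are linearly independent. They are trace-free, so their orthogonal complement $\mathcal D\subset M^{n\times n}$ contains $\mathrm{Id}$.

Let $P$ and $P^\perp$ be the orthogonal projections onto $L$ and $L^\perp$. Set
$$S_\varepsilon=P+\varepsilon P^\perp,\qquad T_\varepsilon=\varepsilon P+P^\perp,$$
so that $S_\varepsilon T_\varepsilon$ is multiplication by $\varepsilon$. For $0<\varepsilon<1$ we give a state $(X,Y,Z)$ the *coordinates* $s=(p,q,g)$, with $g=(\gamma,d)\in\mathbf R^{n+1}\times\mathcal D$, defined by
$$X=S_\varepsilon p,\qquad Y=T_\varepsilon q,\qquad Z-X^tY=\sum_j\gamma_jR_j+\varepsilon d .$$
We write $F(S_\varepsilon p)=\varepsilon f(p)$ and $\iota=(0,\mathrm{Id})$. The points of $K_F$ then have coordinates $(p,Df(p),-f(p)\iota)$.

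For $\theta\in\mathbf R$ let
$$\zeta=\xi_l+\varepsilon\theta\,\eta_l/|\eta_l|^2,\qquad W=W^\varepsilon_{l,\theta}=S_\varepsilon^{-1}(\mathbf R^m\otimes\zeta).$$
Note that $(T_\varepsilon k)\zeta=0$ exactly when $k\perp W$. The space $W$ is spanned by
$$v_l+\theta\,T_\varepsilon(a_l\otimes\eta_l)/|\eta_l|^2\qquad\text{and}\qquad T_\varepsilon(a\otimes\zeta),\quad a\perp a_l.$$
By Lemma 4.1, the map $a\mapsto P^\perp(a\otimes\xi_l)$ has kernel $\mathbf Ra_l$ and image $H_l=L^\perp\cap\sigma_l^\perp$. Also $(a_l\otimes\eta_l)\cdot\sigma_l=|\eta_l|^2$. Hence $W^\varepsilon_{l,\theta}$ extends analytically across $\varepsilon=0$ as a family of $m$-dimensional spaces, with
$$W^0_{l,\theta}=\mathbf R(v_l+\theta\sigma_l)\oplus H_l .$$

For $h\in W$ and $k\perp W$, define $Q(h,k)=(\beta,\mu)\in\mathbf R^{n+1}\times\mathcal D$ by
$$(S_\varepsilon h)^t\,T_\varepsilon k=\sum_j\beta_jR_j+\varepsilon\mu .$$
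At $\varepsilon=0$ we have $Ph=\alpha v_l$ and $P^\perp k=b\sigma_l$ for some $\alpha,b\in\mathbf R$. The left side then equals $\alpha bR_l$, which has no component in $\mathcal D$. Therefore $Q$ also extends analytically across $\varepsilon=0$, and there
$$\beta_l=\alpha b,\qquad\beta_j=0\quad(j\ne l).\tag{4}$$

Let $\mathcal P_l$ be the connected analytic manifold of triples $(\theta,h,k)$ with $h\in W^0_{l,\theta}$ and $k\perp W^0_{l,\theta}$. Let $E_l'$ be the span of the corresponding pairs $(h,k)$. Let $E_l''$ be the span of $\iota$ and the corresponding values $Q(h,k)$. Put $E_l=E'_l\times E''_l$.

**Lemma 4.2.** *The sum $E_0+\dots+E_n$ is the whole coordinate space.*

*Proof.* The space $E'_l$ contains $(v_l,0)$, $(\sigma_l,0)$, $(0,\sigma_l)$, and $(0,k)$ for all $k\in L$ orthogonal to $v_l$. As $l$ varies, these span all pairs.

Now take $\theta=0$ and $h=v_l$. The choice $k=\sigma_l$ gives $Q=(\beta,0)$, with $\beta$ the $l$-th basis vector. For $\eta\perp\xi_l$, the choice $k=S_\varepsilon(a_l\otimes\eta)$ gives $(S_\varepsilon h)^tT_\varepsilon k=\varepsilon\,\xi_l\otimes\eta$. Letting $\varepsilon\to0$, we see that $E_l''$ contains $(0,\mu)$, where $\mu$ is the projection of $\xi_l\otimes\eta$ onto $\mathcal D$.

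It remains to check that these matrices $\xi_l\otimes\eta$ and $\mathrm{Id}$ span $M^{n\times n}$. If $H$ is orthogonal to all of them, then $H$ is trace-free and every $\xi_l$ is an eigenvector of $H^t$. Since any $n$ of the $n+1$ vectors $\xi_l$ are independent, $H$ is a multiple of $\mathrm{Id}$. Thus $H=0$. ∎

We next describe how a state is joined to $K_F$. Fix $l$, $\theta$ and an open ball $\mathcal B\subset M^{m\times n}$ on whose closure $D^2f$ is positive definite. Let $\varepsilon\ge0$. A point $p^*\in\mathcal B$ is the *foot* of $(p,q)$ if
$$h:=p^*-p\in W,\qquad k:=Df(p^*)-q\perp W .$$
The foot is unique by strict convexity. Its existence is stable under small changes of $p,q,\varepsilon$ and $C^2$-small changes of $f$, and it depends continuously on these. By the implicit function theorem it is a $C^1$-function of $(p,q)$. The function
$$\phi(p,q)=f(p^*)-q\cdot h$$
has gradient $(Df(p^*),-h)$. Thus $\phi$ is $C^2$, and $D^2\phi$ is bounded in terms of the upper and lower bounds for $D^2f$ on $\mathcal B$.

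Let $\varepsilon>0$, and let $A$ be a state whose coordinates $(p,q)$ have a foot. Denote by $A^*=(X^*,Y^*,Z^*)$ the point of $K_F$ over $p^*$. Then $X^*-X\in\mathbf R^m\otimes\zeta$ and $Y^*\zeta=Y\zeta$. Consequently
$$(X^*-X)^tY\zeta=\big((X^*-X)\cdot Y\big)\zeta=\varepsilon(h\cdot q)\zeta,$$
and so $Z^*\zeta=X^tY\zeta-\varepsilon\phi\zeta$. We conclude that $A^*-A\in\Lambda_\zeta$ exactly when the *defect*
$$e(A)=(Z-Z^*)\zeta=\sum_j\gamma_jR_j\zeta+\varepsilon\,(d\zeta+\phi\zeta)\tag{5}$$
vanishes.

Expanding the product $X^tY$ along the line through $A$ and $A^*$, we find that the state $A-t(A^*-A)$ has coordinates
$$\Phi(s,t)=\Big(p-th,\ \ q-tk,\ \ (1+t)\big(g-tQ(h,k)\big)+tf(p^*)\iota\Big).\tag{6}$$
We call this map a *step* with index $l$. Formula (6) makes sense for $\varepsilon=0$ as well. It is continuous in $(s,t)$, in $\varepsilon\ge0$ and in $f\in C^2$.

### 4.2. Polyconvex functions

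A finite list of *data* $(p_i,q_i,c_i,N_i)$, with $p_i,q_i\in M^{m\times n}$, $c_i\in\mathbf R$ and $N_i$ a null form, is *compatible* if
$$c_j>c_i+q_i\cdot(p_j-p_i)+N_i\big(P(p_j-p_i)\big)\qquad\text{for all }i\ne j.\tag{7}$$
This is an open condition.

**Lemma 4.3.** *For data near a given compatible list, and for small $\varepsilon\ge0$, there are smooth functions $f^\varepsilon$, depending continuously in $C^2_{\rm loc}$ on the data and on $\varepsilon$, such that:*

1. *$f^0(p_i)=c_i$, $Df^0(p_i)=q_i$, and $D^2f^0(p_i)$ is positive definite.*
2. *For $\varepsilon>0$, the function $\varepsilon f^\varepsilon(S_\varepsilon^{-1}X)$ is strongly polyconvex and is quadratic outside a compact set. It is a smooth convex function of $X$ and its $2\times2$ minors.*
3. *If the list is invariant under $(p_i,q_i)\mapsto(-p_i,-q_i)$, then $f^\varepsilon$ is even.*

*Proof.* Put $\psi(p)=\delta\big(|p|^2+\sqrt{\varrho^2+|p|^2}-\varrho\big)$ and
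$$f_i^\varepsilon(p)=c_i+q_i\cdot(p-p_i)+N_i\big(S_\varepsilon(p-p_i)\big)+\psi(p-p_i).$$
Since $0\le\psi\le\delta(|p|^2+|p|)$, we can choose $\delta>0$ so that $f_i^0(p_j)<c_j$ for $i\ne j$, whatever $\varrho>0$ is. Since $D^2\psi(0)=\delta(2+1/\varrho)$ times the identity, we can then choose $\varrho$ so that $D^2f^0_i(p_i)$ is positive definite.

Let $f_\infty=C(|p|^2-R^2)$ with $R>\max|p_i|$. Take $C\geq\delta$ so large that $f_\infty(p_i)<c_i$ and $f_\infty-f_i^\varepsilon\to\infty$ at infinity. Let $f^\varepsilon$ be the smooth maximum $\mathfrak m$ of the $f_i^\varepsilon$ and $f_\infty$. If the width $w$ is small, then $f^\varepsilon=f_i^\varepsilon$ near $p_i$, and $f^\varepsilon=f_\infty$ outside a compact set. The same constants work for all nearby data and all small $\varepsilon$.

Each of the functions $f_i^\varepsilon-\delta|p|^2$ and $f_\infty-\delta|p|^2$ is a smooth convex function of $X=S_\varepsilon p$ plus a null form in $X$. Also $|S_\varepsilon^{-1}X|^2-|X|^2$ is convex. The assertions now follow from the properties of $\mathfrak m$. ∎

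**Lemma 4.4.** *There are $\bar p^l,\bar q^l\in L$ for $0\le l\le n+1$, and null forms $N^l$, such that $(\bar p^{n+1},\bar q^{n+1})=-(\bar p^0,\bar q^0)$,*
$$h^l:=\bar p^l-\bar p^{l+1}=2v_l,\qquad k^l:=\bar q^l-\bar q^{l+1}\perp v_l\qquad(0\le l\le n),$$
*and the $2n+2$ data $\big(\pm(\bar p^l+h^l),\ \pm(\bar q^l+k^l),\ 0,\ N^l\big)$ are compatible.*

*Proof.* Describe $p\in L$ by its coefficients in the basis $v_l$, and $q\in L$ by the numbers $q\cdot v_l$. Then $p\cdot q$ is the usual scalar product of the two coordinate vectors. Let
$$\Sigma(w_0,\dots,w_n)=(-w_n,w_0,\dots,w_{n-1})$$
act on both kinds of vectors. It preserves the scalar product, and $\Sigma^{n+1}=-1$. Put $\bar p^l=\Sigma^l(1,\dots,1)$ and $\bar q^l=\Sigma^l\bar q^0$. We choose $\bar q^0$ and a quadratic form $G$ on $L$ as follows:
$$n=2:\quad\bar q^0=(1,0,-1),\qquad G(w)=w_0w_1+2w_0w_2;$$
$$n=3:\quad\bar q^0=(2,2,-1,-2),\qquad G(w)=\tfrac52\big(w_1w_2+w_0w_3+\sqrt2\,(w_0w_2+w_1w_3)\big).$$
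The assertions about $h^l$ and $k^l$ are immediate.

We claim that each $G\circ\Sigma^{-l}$ is the restriction to $L$ of a null form. For $n=2$, every product $w_jw_l$ with $j\ne l$ is a multiple of a minor of $X=\sum w_lv_l$. For $n=3$ we have
$$G=\tfrac{5}{\sqrt2}\det\big(X(e_1+e_2),\,Xe_3\big).$$
Moreover $\Sigma$ is induced by $X\mapsto OXB^t$, where $O$ is the rotation by $\pi/4$ and $B$ permutes the $\xi_l$ cyclically. Such a map preserves the class of null forms. This proves the claim, and we choose $N^l$ equal to $-\frac12G\circ\Sigma^{-l}$ on $L$.

Let $p=\bar p^0+h^0=(3,1,\dots,1)$ and $q=\bar q^0+k^0$. Thus $q=(1,-1,-2)$ for $n=2$, and $q=(2,2,-4,-3)$ for $n=3$. By symmetry, (7) reduces to
$$G(w)-q\cdot w>0\qquad\text{for }w=\tfrac12(\Sigma^jp-p),\quad1\le j\le2n+1.$$
The values are as follows.

| $j$ | $w$ for $n=2$ | $G(w)-q\cdot w$ | $w$ for $n=3$ | $G(w)-q\cdot w$ |
|---|---|---|---|---|
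| 1 | $(-2,1,0)$ | $1$ | $(-2,1,0,0)$ | $2$ |
| 2 | $(-2,-1,1)$ | $1$ | $(-2,-1,1,0)$ | $\frac{15}2-5\sqrt2$ |
| 3 | $(-3,-1,-1)$ | $9$ | $(-2,-1,-1,1)$ | $\frac52+\frac52\sqrt2$ |
| 4 | $(-1,-2,-1)$ | $1$ | $(-3,-1,-1,-1)$ | $11+10\sqrt2$ |
| 5 | $(-1,0,-2)$ | $1$ | $(-1,-2,-1,-1)$ | $\frac{13}2+\frac{15}2\sqrt2$ |
| 6 | | | $(-1,0,-2,-1)$ | $5\sqrt2-\frac{13}2$ |
| 7 | | | $(-1,0,0,-2)$ | $1$ |

All of them are positive. ∎

### 4.3. Deformations of the polygon

In this subsection $\varepsilon=0$. For $s=(p,q,g)$ we write $s^\#=(-p,-q,g)$ and $p(s)=p$. We add short sides to the polygon of Lemma 4.4 so that its end point can be steered freely. The use of short steps in spanning directions is the standard accessibility argument of control theory [Kr 74].

**Proposition 4.1.** *There are compatible data $(\pm p_i,\pm q_i,c_i,N_i)$, $1\le i\le r$, indices $l_1\le\dots\le l_r$, numbers $\theta_i\in\mathbf R$ and $t_i^0>0$, and a point $s_0$ with $\gamma=0$, with the following properties. Let $f^0$ be given by Lemma 4.3. Let $\Phi_i$ be the step (6) for $f^0$, $l_i$, $\theta_i$ and a small ball $\mathcal B_i$ centered at $p_i$. Put $s_i=\Phi_i(s_{i-1},t^0_i)$. Then:*

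1. *$s_{i-1}$ has the foot $p_i$, and $|P(p_i-p(s_i))|>1$.*
2. *$s_r=s_0^\#$.*
3. *The map which assigns to $(t_1,\dots,t_r)$ the end point of the corresponding $r$ steps from $s_0$ has surjective derivative at $t^0$.*

*Proof.* **Closing a list of steps.** Suppose that we are given indices $l_i$, triples $(\theta_i,h_i,k_i)\in\mathcal P_{l_i}$, numbers $c_i$, and numbers $t_i\ge0$ which are not all zero. Define $s_i=(\bar p_i,\bar q_i,g_i)$ by
$$(\bar p_0,\bar q_0)=\tfrac12\sum t_i(h_i,k_i),\qquad(\bar p_i,\bar q_i)=(\bar p_{i-1},\bar q_{i-1})-t_i(h_i,k_i),$$
$$g_i=(1+t_i)\big(g_{i-1}-t_iQ(h_i,k_i)\big)+t_ic_i\iota,\qquad g_r=g_0 .$$
The last condition determines $g_0$ uniquely, because $\prod(1+t_i)>1$. We have $s_r=s_0^\#$. Put
$$(p_i,q_i)=(\bar p_{i-1},\bar q_{i-1})+(h_i,k_i),\qquad N_i=N^{l_i}.$$
If the data $(\pm p_i,\pm q_i,c_i,N_i)$ are compatible, then by Lemma 4.3 the point $s_{i-1}$ has the foot $p_i$, and $s_i=\Phi_i(s_{i-1},t_i)$. All these objects depend continuously on the list.

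**Choice of the steps.** For each $l$ in turn we take a *main step* with $(\theta,h,k,c,t)=(0,h^l,k^l,0,1)$. It is followed by $\dim\mathbf E$ *auxiliary steps* with index $l$, for which we first set $t=0$. The points $(\bar p_i,\bar q_i)$ are then those of Lemma 4.4. Let $\hat g_l$ be the value of $g$ after the main step with index $l$. It does not depend on the choice of the auxiliary steps.

For the auxiliary steps, take distinct small nonzero values of $\theta$ and put
$$h=4(v_l+\theta\sigma_l),\qquad k=2k^l+\theta\sigma_l-\theta^2v_l/|v_l|^2,\qquad c=2\theta^2.$$
These triples lie in $\mathcal P_l$. For $\theta=0$ the resulting data are those of the main step. For two values $\theta,\theta'$ with the same $l$, the two sides of (7) differ by
$$2\theta'^2-2\theta^2-4\theta(\theta'-\theta)=2(\theta-\theta')^2>0.$$
All other pairs satisfy (7) by Lemma 4.4 and continuity. So the data are compatible, and they remain so when the parameters of each auxiliary step vary in a small open subset of $\mathcal P_l\times\mathbf R$.

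The velocity $\partial_t\Phi_i$ of an auxiliary step at $t=0$ is
$$\big(-h,\ -k,\ \hat g_l-Q(h,k)+c\,\iota\big).\tag{8}$$
Replace $(h,k)$ by $(\lambda h,\lambda k)$ and compare powers of $\lambda$ and $c$. This shows that the span of (8) over $\mathcal P_l\times\mathbf R$ contains $E_l$. By analyticity, every nonempty open subset of $\mathcal P_l\times\mathbf R$ gives the same span. Choosing the auxiliary steps one at a time in their open sets, we arrange that their velocities span a space containing $E_l$.

**Surjectivity.** We check property 3 for this list. The auxiliary steps with $t=0$ are identity maps. The main step with index $j$ differs from the linear map $(p,q,g)\mapsto(p,q,2g)$ by a map with values in $E_j$. Each $E_j$ is a product, and hence is invariant under this linear map.

A variation $(z',z'')\in E'_l\times E_l''$ produced by the auxiliary steps with index $l$ therefore changes the end point by $(z',2^{n-l}z'')$, modulo $E_{l+1}+\dots+E_n$. By downward induction on $l$, the image of the derivative contains $E_l+\dots+E_n$. It is the whole space by Lemma 4.2.

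**Positive lengths.** Now give all auxiliary steps the length $t=\tau>0$. In the main step with index $l$, replace $k^l$ by $k^l+b_l\sigma_l$; the triple stays in $\mathcal P_l$. By (4), the component $\gamma_l$ of $g_0$ is an affine function of $b_l$ with nonzero slope, and it does not depend on the other $b_j$. It vanishes for $\tau=0$ and $b_l=0$. So there are continuous functions $b_l(\tau)$, with $b_l(0)=0$, which make $\gamma=0$ at $s_0$.

For small $\tau$ the data are still compatible. The derivative in property 3 depends continuously on $\tau$, so it is still surjective. Finally $P(p_i-p(s_i))=(1+t_i)Ph_i$, and $Ph_i$ is close to $2v_l$ or $4v_l$, where $|v_l|\ge1$. Any sufficiently small $\tau>0$ will do. ∎

### 4.4. In-approximation

We fix the objects of Proposition 4.1. We add the mirror steps $i=r+1,\dots,2r$, which have the same indices and the same $\theta_i$, and the opposite balls. Since $f^0$ is even, they lead from $s_0^\#$ back to $s_0$.

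From now on $\varepsilon>0$ is small, and $f$ is any $C^2$-function for which $\|f-f^0\|$ is small. The norm is that of $C^2$ on a fixed ball containing all the closed balls $\overline{\mathcal B_i}$. We write $\zeta_i$ and $e_i$ for the direction and the defect of the $i$-th step.

The following splitting replaces Nash's oscillations. Given $j$ and $b\in\mathbf R$, put $\alpha=|b|^{1/2}$ and $\alpha'=\alpha\operatorname{sign}b$. Split $A=(X,Y,Z)$ with equal weights into $A\pm\Delta$, where
$$\Delta=\big(\alpha v_j,\ \ \alpha'\sigma_j,\ \ \alpha v_j^tY+\alpha'X^t\sigma_j-\alpha(v_j\cdot Y)\,\mathrm{Id}\big).\tag{9}$$
We have $\Delta\in\Lambda_{\xi_j}$, because $\sigma_j\xi_j=0$ and $v_j^tY\xi_j=(v_j\cdot Y)\xi_j$. The coordinates which change become
$$p\pm\alpha v_j,\qquad q\pm\alpha'\sigma_j,\qquad\gamma_j-b,\qquad d\mp\alpha(v_j\cdot q)\,\mathrm{Id}.\tag{10}$$
Thus $\gamma_j$ is shifted by the same amount at both atoms, and no negative power of $\varepsilon$ appears.

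**Lemma 4.5.** *There is $\delta_0>0$, and for each $R$ there is a constant $C$, such that the following holds when $\varepsilon\le\delta_0$ and $\|f-f^0\|\le\delta_0$. Let $A$ be a state with $|(p,q)|\le R$ and $|e_i(A)|\le1$. Suppose that all points within $C|e_i(A)|^{1/2}$ of $(p,q)$ have a foot in $\mathcal B_i$. Then $A$ is the center of mass of a laminate whose atoms satisfy $e_i=0$ and have coordinates within $C|e_i(A)|^{1/2}$ of those of $A$.*

*Proof.* Write $l=l_i$, $\zeta=\zeta_i$ and $e=e_i$. Given $b=(b_j)_{j\ne l}\in\mathbf R^n$, perform the splittings (9) successively for all $j\ne l$. This produces $2^n$ states $A_\kappa$ of equal weight, indexed by the signs $\kappa=(\kappa_j)_{j\ne l}$. By (5) and (10),
$$e(A_\kappa)=e(A)-\mathcal Lb+\varepsilon r_\kappa\zeta,$$
where
$$\mathcal Lb=\sum_{j\ne l}b_jR_j\zeta,\qquad r_\kappa=\phi(p_\kappa,q_\kappa)-\phi(p,q)-q\cdot(p_\kappa-p).$$
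For bounded $b$ we have $|r_\kappa|\le C|b|^{1/2}$. The linear terms cancel in the average $\bar r(b)$ of the $r_\kappa$. Hence $|\bar r(b)|\le C_0|b|$, where $C_0$ depends only on the bound for $D^2\phi$, and not on $R$.

By (3), the inverse of $\mathcal L$ is bounded uniformly for small $\varepsilon$. If $\delta_0$ is small, the continuous map
$$b\mapsto\mathcal L^{-1}\big(e(A)+\varepsilon\bar r(b)\zeta\big)$$
sends the ball $|b|\le2\|\mathcal L^{-1}\|\,|e(A)|$ into itself. Choose a fixed point $b$ by Brouwer's theorem. Then
$$e(A_\kappa)=\varepsilon(r_\kappa-\bar r)\zeta.$$

It remains to remove this fluctuation. Averaging over one sign at a time, write $r_\kappa-\bar r=\sum_j\kappa_j\rho_j$, where $\rho_j$ depends only on the signs preceding $\kappa_j$, and $|\rho_j|\le C|b|^{1/2}$. In the $j$-th splitting, add the matrix
$$-\varepsilon\rho_j\,\frac{\zeta\otimes\eta_j}{\eta_j\cdot\zeta}$$
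to the third component of $\Delta$. The denominator is bounded away from zero by Lemma 4.1. The added matrix annihilates $\xi_j$, so the splitting still has its direction in $\Lambda$. It does not affect $X$ or $Y$, and hence it does not affect the later increments (9).

The total change of $Z\zeta$ at the atom $A_\kappa$ is $-\varepsilon(r_\kappa-\bar r)\zeta$, so all the defects now vanish. The change of $Z$ is $O(\varepsilon|b|^{1/2})$, so the coordinates change by $O(|b|^{1/2})$. Together with (10), this proves the lemma. ∎

Call $(A^*,B)$ an *arm* if, for some $i$, the state $A^*\in K_F$ lies over a point of $\mathcal B_i$, and
$$B-A^*\in\Lambda_{\zeta_i},\qquad|X_B-X_{A^*}|>1.$$
Put $\lambda_0=(1+\frac12\min_it_i^0)^{-1}$. For $V\subset\mathbf E$ define
$$\mathcal T(V)=\{(1-\lambda)A^*+\lambda B:\ (A^*,B)\text{ is an arm},\ B\in V,\ 0<\lambda<\lambda_0\},\qquad V^+=\mathcal T(V)^{\rm lc}.$$

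**Lemma 4.6.** *Let $\varepsilon\le\delta_0$ and $\|f-f^0\|\le\delta_0$. If $V$ is open, then $V^+$ is open.*

*Proof.* Let $A=(1-\lambda)A^*+\lambda B\in\mathcal T(V)$, with an arm belonging to the $i$-th step. Then $A$ has a foot in $\mathcal B_i$, the corresponding point of $K_F$ is $A^*$, and $e_i(A)=0$.

Every state $A_1$ close to $A$ with $e_i(A_1)=0$ also lies in $\mathcal T(V)$. Indeed, $B_1=A_1^*+(A_1-A_1^*)/\lambda$ is close to $B$, and $(A_1^*,B_1)$ is an arm. By Lemma 4.5, a full neighborhood of $A$ therefore lies in $V^+$. It follows that
$$V^+\subset(\operatorname{int}V^+)^{\rm lc}\subset V^+,$$
and the set in the middle is open. ∎

Let $\mathcal U(s,\rho)$ denote the open set of states whose coordinates are at distance less than $\rho$ from $s$.

**Proposition 4.2.** *There are $\rho>0$ and $\delta_1\in(0,\delta_0]$ such that, if $\varepsilon\le\delta_1$ and $\|f-f^0\|\le\delta_1$, the sets*
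$$V_0=\mathcal U(s_0,\rho)\cup\mathcal U(s_0^\#,\rho),\qquad V_{j+1}=V_j^+$$
*satisfy $V_0\subset V_r$.*

*Proof.* By Proposition 4.1 and the implicit function theorem, $s_0$ has a compact neighborhood $\mathcal C$ in the subspace $\{\gamma=0\}$ with the following property. For $s\in\mathcal C$ there are lengths $t_i(s)>t_i^0/2$, continuous in $s$, for which the steps with $\varepsilon=0$ and $f=f^0$ lead through points
$$s=s^0,\ s^1,\ \dots,\ s^r=s_0^\#.$$
We may assume that each $s^{i-1}$ has a foot $p^*\in\mathcal B_i$ with $|P(p^*-p(s^i))|>1$.

By (4) and (6), a step with index $l$ multiplies each $\gamma_j$, $j\ne l$, by a positive number. The indices are nondecreasing, and $\gamma=0$ at both ends. Hence
$$\gamma_j=0\quad\text{at }s^{i-1}\text{ for all }j\ne l_i.\tag{11}$$

Choose $\rho$ so small that every state in $\mathcal U(s_0,\rho)$ is the center of mass of a laminate whose atoms have coordinates in $\mathcal C$. This is possible independently of $\varepsilon$. Indeed, the splittings (9) with $b=\gamma_j$, $j=0,\dots,n$, make $\gamma=0$ and move the coordinates by $O(\sqrt\rho)$.

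Put $\rho_r=\rho$. We claim that, given $\rho_i>0$, there is $\rho_{i-1}>0$ such that
$$\mathcal U(s^{i-1},\rho_{i-1})\subset\mathcal U(s^i,\rho_i)^+\tag{12}$$
for all $s\in\mathcal C$, provided that $\varepsilon\le\rho_{i-1}$ and $\|f-f^0\|\le\rho_{i-1}$.

Let $A$ belong to the left side of (12). Since $R_{l_i}\zeta_i=O(\varepsilon)$, formulas (5) and (11) give $|e_i(A)|\le C\rho_{i-1}$. By Lemma 4.5, $A$ is the center of mass of a laminate whose atoms $A_1$ satisfy $e_i(A_1)=0$ and have coordinates within $C\rho_{i-1}^{1/2}$ of $s^{i-1}$. For such an atom put
$$B=A_1-t_i(s)\,(A_1^*-A_1).$$
The coordinates of $B$ are given by (6). By the continuity of (6), they tend to $s^i$ as $\rho_{i-1}\to0$, uniformly for $s\in\mathcal C$. So for small $\rho_{i-1}$ we have $B\in\mathcal U(s^i,\rho_i)$. Moreover $(A_1^*,B)$ is an arm, because $PX=Pp$ for every state. Finally,
$$A_1=(1-\lambda)A_1^*+\lambda B\qquad\text{with }\lambda=(1+t_i(s))^{-1}<\lambda_0.$$
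This proves (12).

Let $\delta_1$ be the smallest of $\delta_0,\rho_0,\dots,\rho_r$. The operation $V\mapsto V^+$ preserves inclusions. Applying (12) $r$ times, we find that every state with coordinates in $\mathcal C$ lies in $V_r$. Since $V_r^{\rm lc}=V_r$, we obtain $\mathcal U(s_0,\rho)\subset V_r$. The mirror steps give the same for $s_0^\#$. ∎

### 4.5. Stationary points with nowhere continuous gradients

*Proof of Theorem 4.1.* Let $f^\varepsilon$ be the functions of Lemma 4.3 for the data of Proposition 4.1. Fix $\varepsilon\le\delta_1$ so small that $\|f^\varepsilon-f^0\|\le\delta_1/2$, and put
$$F_0(X)=\varepsilon f^\varepsilon(S_\varepsilon^{-1}X).$$
This function is smooth and strongly polyconvex, and its second derivatives are bounded. If $F$ is sufficiently close to $F_0$ in $C^2$ on a large ball, then $f(p)=\varepsilon^{-1}F(S_\varepsilon p)$ satisfies $\|f-f^0\|\le\delta_1$.

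Let $K$ be the compact part of $K_F$ lying over the balls $\overline{\mathcal B_i}$, and let $U=V_1\cup\dots\cup V_r$. The set $U$ is open by Lemma 4.6, and it contains $V_0$ by Proposition 4.2. It is bounded, since it lies in the convex hull of $K\cup V_0$. Each point of $V_j$, $1\le j\le r$, is the center of mass of a laminate supported in $\mathcal T(V_{j-1})$, where
$$V_{j-1}\subset U\qquad\text{and}\qquad\mathcal T(V_{j-1})\subset V_j\subset U.$$
Thus the hypotheses of Theorem 3.1 hold.

Let $(X_0,Y_0,Z_0)$ be the state with coordinates $s_0$. Choose $\delta$ so that $(X,Y_0,Z_0)\in V_0$ whenever $|X-X_0|<\delta$. These choices do not depend on $F$. Suppose first that $v$ is piecewise affine with $|\nabla v-X_0|<\delta$.

Cover $\Omega$ up to a null set by disjoint small balls, compactly contained in $\Omega$, on each of which $v$ is affine. On each ball apply Theorem 3.1 with $A_0=(\nabla v,Y_0,Z_0)$. The resulting perturbations are uniformly bounded, so their sum $(\nabla\varphi,Y,Z)$ is a perturbation in $\Omega$. Put $u=v+\varphi$. Then
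$$(\nabla u,\ Y_0+Y,\ Z_0+Z)\in K_F\quad\text{a.e.},$$
and the last two components are divergence-free. This gives assertion 1, and Theorem 3.1 gives assertion 2. On each ball, $|\varphi|$ is at most a fixed constant times the radius. Choosing the balls small enough gives a fine $C^0$-approximation.

The gradient of $u$ takes its values in the compact set $S_\varepsilon\big(\bigcup\overline{\mathcal B_i}\big)$, near which $D^2F$ is positive definite. Assertion 3 follows from Taylor's formula and (1).

It remains to arrange $X_0=0$. Replace $F_0$ and $F$ by $F_0(X_0+\cdot)$ and $F(X_0+\cdot)$, and replace $u$ by $u-X_0x$. This preserves strong polyconvexity and equation (1). It changes the tensor in (2) by the divergence-free field $-X_0^tDF(\nabla u)$, so it preserves (2) as well. ∎

### 4.6. Other dimensions and parametric integrands

**Corollary 4.1.** *Let $m,n\ge2$ and $(m,n)\ne(2,2)$. There is a smooth strongly polyconvex $F$ on $M^{m\times n}$ with bounded second derivatives such that, for every bounded open $\Omega\subset\mathbf R^n$, the integral $I$ has a Lipschitz stationary point satisfying assertions 2 and 3 of Theorem 4.1.*

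*Proof.* Choose $(m_0,n_0)\in\{(3,2),(2,3)\}$ with $m_0\le m$ and $n_0\le n$. Let $X'$ be the upper left $m_0\times n_0$ block of $X$, and let $x'$ consist of the first $n_0$ coordinates of $x$. Take $F_0$ and a solution $u_0$ on a large ball from Theorem 4.1. Put
$$F(X)=F_0(X')+|X|^2-|X'|^2,\qquad u(x)=(u_0(x'),0).$$
Equation (1) is clear. The tensor in (2) is block diagonal. Its first block is the tensor of $u_0$, and its second block $-F_0(\nabla u_0)\,\mathrm{Id}$ depends only on $x'$. So (2) holds too. The gradient of $u$ oscillates as that of $u_0$ does, and $D^2F$ is positive definite near its range. ∎

We call a norm *smooth and uniformly convex* if it is smooth away from the origin and its Hessian is positive definite transversally to the rays.

**Corollary 4.2.** *Let $m,n\ge2$ and $(m,n)\ne(2,2)$. There are a smooth uniformly convex norm $\Psi$ on $\bigwedge^n\mathbf R^{n+m}$ and a Lipschitz map $u\colon\Omega\to\mathbf R^m$ with the following property. The graph of $u$, with unit tangent $n$-vector $\vec T$, is stationary in $\Omega\times\mathbf R^m$ for $\int\Psi(\vec T)\,d\mathcal H^n$, but it is not a $C^1$-submanifold near any of its points.*

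*Proof.* Let $M(X)$ be the vector of all minors of $X$. In a suitable orthonormal basis, the wedge product of the columns of $\binom{\mathrm{Id}}X$ is $(1,M(X))$.

By Lemma 4.3, $F_0$ is a smooth convex function of the minors of $X'$. Add a small multiple of the sum of their squares, which Theorem 4.1 allows. Then add the squares of all the other minors of $X$. These vanish to second order when $X$ is zero outside the block $X'$. As in Corollary 4.1, we obtain a nowhere $C^1$ Lipschitz stationary point $u$ for an integrand $F=\mathcal G(M(X))$, where $\mathcal G$ is smooth and $D^2\mathcal G$ is positive definite.

Choose $R$ with $\|M(\nabla u)\|_\infty<R$. For large $C$, define
$$\tilde{\mathcal G}(M)=\mathfrak m\Big(\mathcal G(M)+C\sqrt{1+4R^2},\ \ C\sqrt{1+|M|^2}\Big)\qquad\text{for }|M|\le4R.$$
This equals the first entry for $|M|\le R$ and the second entry for $3R\le|M|\le4R$. Extend it by the second entry. Then $\tilde{\mathcal G}$ is smooth and positive, and its Hessian is positive definite.

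The function $\Psi(t,M)=|t|\,\tilde{\mathcal G}(M/t)$ is even and homogeneous of degree one. It agrees with $C\sqrt{t^2+|M|^2}$ in a conical neighborhood of $\{t=0\}$. It is therefore a smooth uniformly convex norm. Near the range of $\nabla u$, the integrand $\tilde F(X)=\Psi(1,M(X))$ differs from $F$ by a constant, so $u$ is stationary for $\tilde F$.

Take a smooth vector field with compact support in $\Omega\times\mathbf R^m$. Let $(\varphi',\varphi'')$ be its composition with $x\mapsto(x,u(x))$; this is a compactly supported Lipschitz map. For small $t$, the graph displaced by $t$ times the field has energy
$$\int_\Omega\det(\mathrm{Id}+t\nabla\varphi')\ \tilde F\big((\nabla u+t\nabla\varphi'')(\mathrm{Id}+t\nabla\varphi')^{-1}\big).$$
The derivative at $t=0$ is
$$\int_\Omega D\tilde F(\nabla u)\cdot\nabla\varphi''-\big(\nabla u^tD\tilde F(\nabla u)-\tilde F(\nabla u)\,\mathrm{Id}\big)\cdot\nabla\varphi',$$
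which vanishes by (1) and (2). Finally, if a Lipschitz graph is a $C^1$-submanifold near a point, then its defining map is $C^1$ there. ∎

*Remark.* The construction depends on the structure described in Lemma 4.1, which does not exist for $m=n=2$. When $n=2$, property (3) needs three pairwise independent directions $\xi_l$, and matrices $\sigma_l=b_l\otimes\xi_l^\perp$ with $a_l\cdot b_l\ne0$. Orthogonality of $\sigma_l$ to $v_j$ forces $a_j\cdot b_l=0$ for $j\ne l$. So $a_0,a_1,a_2$ are independent, and $m\ge3$. Partial regularity of stationary maps from $\mathbf R^2$ to $\mathbf R^2$ remains open.
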